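\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\def\co{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\ind}{{\rm ind}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Uni}{{\rm U}}
\newcommand{\PU}{{\rm PU}}

\begin{document}
\title{The deformation representation ring and operator norm
  instability of Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that an infinite linear group with Kazhdan's property (T) is
never stable in the operator norm: it has almost representations by
unitary matrices that stay a fixed distance from all representations.
This includes $\SL_n(\mb Z)$ for every $n \geq 3$ and all lattices in
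simple Lie groups of higher rank.  The obstruction comes from counting
irreducible representations inside an almost
representation, and it persists when the cohomological obstructions
vanish.
\end{abstract}

A list of unitary matrices may satisfy the relations of a group up to
a small error in the operator norm.  The group is called {\em
  matricially stable\/} if such a list is always close to an exact
solution, with estimates independent of the size of the matrices.
Finitely generated virtually free groups have this property, as do
twelve of the seventeen wallpaper groups \cite{ess}.  Voiculescu
\cite{voi83} and Kazhdan \cite{kazhdan} showed that it fails for $\mb
Z^2$ and for the groups of closed orientable surfaces of higher genus.

These failures are cohomological.  Dadarlat \cite{dadarlat} proved, for
a class of groups containing all finitely generated linear groups,
that nonzero rational cohomology in a positive even degree prevents
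stability.  Bader, Lubotzky, Sauer and Weinberger \cite{blsw} applied
this to cocompact lattices in real semisimple Lie groups, excepting
the groups locally isomorphic to $\SL_3(\mb R)$ or ${\rm SO}(2m+1,1)$.
The criterion also says nothing about $\SL_3(\mb Z)$, $\SL_4(\mb Z)$ or
$\SL_5(\mb Z)$, which have no such cohomology (\cite{soule},
\cite{leeszczarba}).

In this article we settle the stability problem for linear groups with
property (T): no infinite one is stable.  More generally, a Kazhdan
group with an infinite linear quotient is not stable, and neither is a
finitely generated linear group with an infinite Kazhdan subgroup.
The precise statement is Theorem~\ref{thm:main}.  To our knowledge it
is new already for $\SL_3(\mb Z)$, and it removes $\SL_3(\mb R)$ from
the exceptions above.

Our obstruction can be phrased using Lawson's description \cite{lawson} of the
$K$-theory of the unitary representations of a group.  Modulo the Bott
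element it is a ``deformation representation ring,'' built out of
cells that parameterize irreducible representations, one dimension at
a time.  For a Kazhdan group these cells are points.  The class of a
representation $\psi$ is then determined by the number $m_\tau(\psi)$
of times that it meets each cell $\tau$, and in particular
\[
\dim \psi = \sum_\tau m_\tau(\psi) \dim \tau.
\]
We will show that all of the numbers $m_\tau$ extend at once to almost
representations, so that this identity is a necessary condition for
being near a representation.  We then construct almost
representations for which its two sides differ by one.

Becker and Lubotzky \cite{beckerlubotzky} used a discrepancy of one
dimension to show that infinite hyperlinear Kazhdan groups are not
stable in the normalized Hilbert--Schmidt norm.  They delete a row and
a column from a representation, which is not a small change in the
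operator norm.  Here the extra dimension is the Fredholm index of
Kasparov's $\gamma$-element.  The device of cutting a $K$-homology
class down to matrices is taken from Dadarlat \cite{dadarlat} and
Kubota \cite{kubota}.  In their work the result is tested against the
image of the assembly map.  Our examples pass all of those tests
(Corollary~\ref{cor:invisible}).

In the last section we return to the Bott map.  The same spectral gap
gives hyperbolic groups of dimension two for which Bott periodicity in
deformation $K$-theory fails in any prescribed high range.

\section{Definitions}
\label{sec:definitions}

Groups are countable and discrete, representations are unitary, and
norms are operator norms.

An {\em asymptotic representation\/} of $G$ is a sequence of functions
$\phi_k\co G \to \Uni(n_k)$ such that
\[
\|\phi_k(gh) - \phi_k(g)\phi_k(h)\| \to 0
\]
for all $g, h \in G$.  Following \cite{dadarlat}, we call $G$ {\em
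  weakly stable\/} if for each asymptotic representation there are
finite-dimensional representations $\sigma_k$ and $\rho_k$ such that
\[
\|\phi_k(g) \oplus \sigma_k(g) - \rho_k(g)\| \to 0
\]
for all $g$.  Matricial stability is the stronger requirement that we
can take $\sigma_k = 0$.

A function $\psi$ from $G$ to the operators on a Hilbert space is {\em
  symmetric\/} if $\psi(1) = 1$ and $\psi(g^{-1}) = \psi(g)^*$.  We
extend functions linearly to $M_r(\mb C) \otimes \mb C[G]$; a symmetric
function then preserves self-adjoint elements.  For a self-adjoint
matrix $b$, let $\nu(b)$ be the number of negative eigenvalues, counted
with multiplicity.

Now let $\Lambda$ be a group with a finite generating set $S =
S^{-1}$.  For functions $\psi$ and $\psi'$ acting on the same space,
write
\[
d(\psi,\psi') = \max_{s \in S} \|\psi(s) - \psi'(s)\|.
\]
An $r$-dimensional representation $\tau$ of $\Lambda$ determines a
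self-adjoint element
\[
\Delta_\tau = 1 - \frac{1}{|S|} \sum_{s \in S} \overline{\tau(s)}
\otimes s \ \in\ M_r(\mb C) \otimes \mb C[\Lambda].
\]
We write $\Delta$ when $\tau$ is trivial of dimension one.  For any
representation $\pi$, the operator $\pi(\Delta_\tau) = (\bar\tau \otimes
\pi)(\Delta)$ is positive, with kernel $\Hom_\Lambda(\tau,\pi)$.

The group $\Lambda$ has {\em property (T;FD)\/} \cite{lubotzkyzimmer}
if there is a $\kappa > 0$ such that the spectrum of $\pi(\Delta)$ lies
in $\{0\} \cup [2\kappa,\infty)$ for every finite-dimensional
representation $\pi$.  Kazhdan's property (T) is the same condition
imposed on all representations, and so it implies (T;FD).

Finally, we recall what we need from \cite{lawson}.  The deformation
representation ring $R[\Lambda]$ is the connective spectrum of the
topological abelian monoid
\[
\Rep(\Lambda) = \coprod_n \Hom(\Lambda,\Uni(n))/\Uni(n).
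\]
The deformation $K$-theory ${\cal K}\Lambda$ is the connective spectrum
obtained by using homotopy orbits instead.  Let $R_N$ be the based
space obtained from $\Hom(\Lambda,\Uni(N))$ by collapsing the
reducible representations.  By \cite[Corollary~2]{lawson},
$R[\Lambda]$ is the homotopy colimit of spectra $R^{(N)}$, with
$R^{(0)}$ trivial, that fit into cofiber sequences
\begin{equation}
\label{eq:layers}
R^{(N-1)} \to R^{(N)} \to {\rm H}\mb Z \wedge (R_N/\PU(N)).
\end{equation}
By \cite[Corollary~4]{lawson}, the Bott map $\beta$ fits into a cofiber
sequence
\begin{equation}
\label{eq:bott}
\Sigma^2 {\cal K}\Lambda \stackrel{\beta}{\to} {\cal K}\Lambda \to
R[\Lambda].
\end{equation}

\section{Cells of the representation ring}

In this section $\Lambda$ has property (T;FD), with constant $\kappa$.
Set
\[
a_\tau = \Delta_\tau - \kappa.
\]
If $\pi$ is any direct sum of finite-dimensional representations, then
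so is $\bar\tau \otimes \pi$.  Hence the spectrum of $\pi(a_\tau)$ lies
in $\{-\kappa\} \cup [\kappa,\infty)$, and its negative spectral
subspace is $\Hom_\Lambda(\tau,\pi)$.

For a symmetric function $\psi$ on a finite-dimensional space, define
\[
m_\tau(\psi) = \nu(\psi(a_\tau)).
\]
This is additive under direct sums.  Since the matrices $\tau(s)$ are
unitary, symmetric functions satisfy
\begin{equation}
\label{eq:uniform}
\|\psi(a_\tau) - \psi'(a_\tau)\| \leq d(\psi,\psi').
\end{equation}
The right-hand side does not involve $\tau$, and this lets us treat all
the layers of (\ref{eq:layers}) together.  Uniformity of this kind was
exploited by Wassermann \cite{wassermann}.

\begin{prop}
\label{prop:count}
Let $\rho$ be a finite-dimensional representation of $\Lambda$, and
$\psi$ a symmetric function with $d(\psi,\rho) < \kappa$.  Then
\[
m_\tau(\psi) = \dim \Hom_\Lambda(\tau,\rho)
\]
for every $\tau$.
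\end{prop}

\begin{proof}
The matrix $\rho(a_\tau)$ has no eigenvalue in $(-\kappa,\kappa)$.  By
(\ref{eq:uniform}), every matrix on the segment from $\rho(a_\tau)$ to
$\psi(a_\tau)$ is self-adjoint and invertible.  Therefore $\nu$ is
constant along the segment.
\end{proof}

\begin{cor}
\label{cor:cells}
The homotopy of $R[\Lambda]$ is concentrated in degree zero, and
$\beta\co \pi_j {\cal K}\Lambda \to \pi_{j+2} {\cal K}\Lambda$ is an
isomorphism for $j \geq 0$.  The group $\pi_0 {\cal K}\Lambda \cong
\pi_0 R[\Lambda]$ is free abelian on the finite-dimensional
irreducible representations $\tau$, with coordinates $m_\tau$.

If a symmetric function $\psi$ is at distance less than $\kappa$ from
a finite-dimensional representation, then
\begin{equation}
\label{eq:dimension}
\dim \psi = \sum_{\tau\ {\rm irreducible}} m_\tau(\psi) \dim \tau.
\end{equation}
\end{cor}

\begin{proof}
By the proposition, two representations at distance less than $\kappa$
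have the same multiplicities, and so are isomorphic.  The orbits in
the compact space $\Hom(\Lambda,\Uni(N))$ are therefore open.  Thus
$R_N/\PU(N)$ is a finite discrete set, consisting of the basepoint and
the irreducible representations of dimension $N$.

The sequences (\ref{eq:layers}) now give the homotopy of $R[\Lambda]$
by induction on $N$, and Schur's lemma identifies the coordinates with
the $m_\tau$.  The statements about ${\cal K}\Lambda$ follow from the
long exact sequence of (\ref{eq:bott}).  Finally, if $d(\psi,\rho) <
\kappa$, then $[\rho] = \sum m_\tau(\psi) [\tau]$ in $\pi_0 R[\Lambda]$
by the proposition.  Taking dimensions gives (\ref{eq:dimension}).
\end{proof}

\begin{rmk}
For Kazhdan groups the isolation of irreducible representations is due
to Wang \cite{wang}, and its consequences for deformation $K$-theory
were studied by Ramras \cite{ramrasas}.  The instability theorem uses
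only $\pi_0$.  The higher groups indicate why a new construction is
needed: Voiculescu's matrices model the fundamental class of the torus
of characters, which generates $\pi_2 R[\mb Z^2]$, and $R[\Lambda]$ has
no such class.
\end{rmk}

\section{Truncations of block diagonal representations}
\label{sec:truncation}

We next describe how to turn a Fredholm operator into an asymptotic
representation, and how to compute the numbers $\nu$ for the result.
The construction is a version of those in \cite{dadarlat} and
\cite{kubota}.  We give the details because we need an estimate that
holds for infinitely many matrices simultaneously.

Suppose that $b_0$ and $b_1$ are invertible self-adjoint operators with
compact difference.  By functional calculus, their negative spectral
projections $e_0$ and $e_1$ also have compact difference.  We use two
consequences.
\begin{itemize}
\item[(a)] If the segment from $b_0$ to $b_1$ consists of invertible
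  operators, then $e_1$ maps the range of $e_0$ to the range of $e_1$
  by a Fredholm operator of index zero.  Indeed, the projections $e_t$
  along the segment vary continuously in norm, and the Fredholm
  operators $e_t e_0$ between the ranges start at the identity.
\item[(b)] If a Fredholm operator $T$ commutes with $b_0$ modulo
  compact operators, then its compressions to the ranges of $e_0$ and
  $e_1$ are Fredholm of the same index.  Indeed, the two operators
  $e_i T e_i + (1 - e_i)$ have the same invertible image in the Calkin
  algebra.
\end{itemize}

Let $\pi$ be a representation of a group $G$, and $T$ a Fredholm
operator commuting with each $\pi(g)$ modulo compact operators.  If $a
\in M_r(\mb C) \otimes \mb C[G]$ is self-adjoint and $\pi(a)$ is
invertible, let
\[
\ind(\pi,T;a)
\]
be the index of the compression of $1 \otimes T$ to the negative
spectral subspace of $\pi(a)$.  We omit the factor $1 \otimes (-)$ from
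the notation below.

Now let $\eta = \bigoplus_{i \geq 1} \eta_i$ be a sum of
finite-dimensional representations of $G$, acting on $H$.  Write $P_k$
for the projection onto the first $k$ summands, and $\eta =
\eta_{\leq k} \oplus \eta_{>k}$ for the corresponding splitting.
Suppose that $T\co H \to H$ is an isometry with one-dimensional
cokernel, and that $[\eta(g),T]$ is compact for all $g$.

Let $H_k$ be the orthogonal complement of $T(1-P_k)H$, and let
$\psi_k(g)$ be the compression of $\eta(g)$ to $H_k$.  Then $\psi_k$ is
a symmetric function, and
\begin{equation}
\label{eq:plusone}
\dim \psi_k = \dim \eta_{\leq k} + 1.
\end{equation}
There is a unitary operator
\[
Y_k\co H_k \oplus (1-P_k)H \to H, \qquad (\xi,\zeta) \mapsto \xi +
T\zeta,
\]
and we define an error term
\[
E_k(g) = Y_k^* \eta(g) Y_k - \psi_k(g) \oplus \eta_{>k}(g).
\]

\begin{prop}
\label{prop:truncate}
Each $E_k(g)$ is compact, and $\|E_k(g)\| \to 0$ as $k \to \infty$.
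There is an asymptotic representation $\phi_k$ such that $\|\phi_k(g) -
\psi_k(g)\| \to 0$ for all $g$.
\end{prop}

\begin{proof}
Put $C_k(g) = [\eta(g),T](1-P_k)$.  This is compact, and its norm tends
to zero because the projections $1-P_k$ tend strongly to zero.  For
$\zeta \in (1-P_k)H$ we have
\[
\eta(g) T \zeta = T \eta_{>k}(g)\zeta + C_k(g)\zeta.
\]
Hence the second column of the block matrix $E_k(g)$ is $Y_k^* C_k(g)$.
The upper left entry is zero by the definition of $\psi_k$.  The lower
left entry is the adjoint of the upper right entry of $E_k(g^{-1})$.
This proves the first statement.

Since $Y_k^* \eta Y_k$ is a representation, it follows that
\[
\|\psi_k(gh) - \psi_k(g)\psi_k(h)\| \to 0.
\]
In particular $\|\psi_k(g)^* \psi_k(g) - 1\| \to 0$.  We may take
$\phi_k(g)$ to be the unitary factor in a polar decomposition of the
matrix $\psi_k(g)$.
\end{proof}

\begin{prop}
\label{prop:index}
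Let $a \in M_r(\mb C) \otimes \mb C[G]$ be self-adjoint, and suppose
that the spectrum of $\eta(a)$ is disjoint from $(-\delta,\delta)$.
For every $k$ with $\|E_k(a)\| < \delta$, we have
\[
\nu(\psi_k(a)) = \nu(\eta_{\leq k}(a)) - \ind(\eta,T;a).
\]
\end{prop}

\begin{proof}
Let $e$ be the negative spectral projection of $\eta(a)$.  Its range
splits as $L = L_{\leq k} \oplus L_{>k}$, where $\dim L_{\leq k} =
\nu(\eta_{\leq k}(a))$.  Let $L'$ be the negative spectral subspace of
$\psi_k(a)$.

The operators $\psi_k(a) \oplus \eta_{>k}(a)$ and $Y_k^* \eta(a) Y_k$
have compact difference, and the segment between them consists of
invertible operators.  By (a), the map
\[
e Y_k\co L' \oplus L_{>k} \to L
\]
has index zero.  Its restriction to $L_{>k}$ therefore has index
$-\dim L'$.  On the other hand, this restriction agrees with that of
$eT\co L \to L$, and so it has index $\ind(\eta,T;a) - \dim L_{\leq
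  k}$.  Equating the two gives the result.
\end{proof}

\section{The $\gamma$-element and instability}

We need two results from operator algebras in order to produce the
isometry $T$.

The first is Voiculescu's absorption theorem \cite{voi76}.  Let $\eta$
and $\pi$ be unital representations of a separable $C^*$-algebra on
separable Hilbert spaces $H$ and $H'$.  Suppose that $\pi(x) = 0$
whenever $\eta(x)$ is compact.  Then there is a unitary $W\co H \to H
\oplus H'$ such that
\[
W \eta(x) W^* - \eta(x) \oplus \pi(x)
\]
is compact for all $x$.

The second concerns Kasparov's ring $KK^Q(\mb C,\mb C)$ for a group $Q$
\cite{kasparov}.  Its elements are represented by two representations
$H^\pm$ of $Q$ and an operator $F\co H^+ \to H^-$ which is unitary and
equivariant modulo compact operators.  A {\em $\gamma$-element\/} is a
class $\gamma$ in this ring with the following properties.
\begin{itemize}
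\item It is the product of classes in $KK^Q(\mb C,A)$ and $KK^Q(A,\mb
  C)$, where $A$ is a separable $Q$-$C_0(Z)$-algebra for a proper
  $Q$-space $Z$.
\item We have $1 \otimes \gamma = 1$ in $KK^Q(C_0(X),C_0(X))$ for every
  proper $Q$-space $X$.
\end{itemize}
Here spaces are locally compact and second countable.  The case $X =
Q$ shows that an operator representing $\gamma$ has index one.  Tu
\cite{tu} proved that every group which embeds coarsely in Hilbert
space has a $\gamma$-element.

Write $\lambda$ for the sum of countably many copies of the regular
representation of $Q$.

\begin{prop}
\label{prop:gamma}
If $Q$ has a $\gamma$-element, there is an isometry $V$ with
one-dimensional cokernel, commuting with $\lambda$ modulo compact
operators, such that $V^*$ represents $\gamma$.
\end{prop}

\begin{proof}
The product defining $\gamma$ is represented by an operator $F$ on a
graded Hilbert space ${\cal E} \otimes_A {\cal H} = H^+ \oplus H^-$,
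where ${\cal E}$ is a Hilbert $A$-module.  The central action of
$C_0(Z)$ on $A$ gives a nondegenerate covariant action on ${\cal E}$,
and hence on $H^\pm$.

As $Z$ is proper, there is a continuous function $c\co Z \to [0,1]$
with $\sum_{g} (g \cdot c)^2 = 1$.  The formula
\[
\xi \mapsto \sum_{g \in Q} \delta_g \otimes c\, g^{-1} \xi
\]
defines an equivariant isometry from $H^\pm$ to $\ell^2(Q) \otimes
H^\pm$, where $Q$ acts only on the first factor of the target.  Thus
$H^\pm$ are summands of $\lambda$.  Since $\lambda$ is a countable sum
of copies of itself, $H^\pm \oplus \lambda \cong \lambda$.

After replacing $F$ by $F \oplus 1$, we may therefore assume that $H^+
= H^- = \lambda$.  The operator $F^*$ is unitary modulo compact
operators and has index $-1$.  By polar decomposition, it is a compact
perturbation of an isometry $V$ with one-dimensional cokernel.
\end{proof}

Recall that a group is {\em maximally almost periodic\/} if its
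finite-dimensional representations separate points.  This holds for
residually finite groups.

\begin{thm}
\label{thm:main}
Let $G$ be a group, and $\Lambda \subset G$ a finitely generated
subgroup having property (T;FD) with constant $\kappa$.  Suppose there
is a homomorphism $q\co G \to Q$ such that $q(\Lambda)$ is infinite,
$Q$ is maximally almost periodic, and $Q$ has a $\gamma$-element.

Then $G$ has an asymptotic representation $\phi_k$ such that, for all
large $k$,
\[
d(\phi_k \oplus \sigma, \rho) \geq \kappa/2
\]
for all finite-dimensional representations $\sigma$ and $\rho$ of
$\Lambda$ with $\dim \rho = \dim \phi_k + \dim \sigma$.  In particular,
$G$ is neither matricially stable nor weakly stable.
\end{thm}

\begin{proof}
We regard representations of $Q$ as representations of $G$ by means of
$q$.

Given a finite subset of $Q \setminus \{1\}$, choose a
finite-dimensional representation $\omega$ of $Q$ which is nontrivial
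on each of its elements.  The normalized character of $\omega \oplus
1$ has absolute value less than one on this subset, so the normalized
characters of its tensor powers tend to zero there.  Hence there is a
sequence of finite-dimensional representations of $Q$ whose normalized
characters converge pointwise to the characteristic function of
$\{1\}$.  Let $\eta$ be their direct sum, with each one repeated
infinitely often.

If $x$ lies in the full group $C^*$-algebra $C^*Q$ and $\eta(x)$ is
compact, then $\eta(x) = 0$ because of the repetition.  The normalized
characters then vanish on $x^*x$.  So does their limit, the canonical
trace, and therefore $\lambda(x) = 0$.

This has two consequences.  First, the spectrum of $\lambda(a)$ is
contained in that of $\eta(a)$ for every matrix $a$ over $C^*Q$.
Second, Voiculescu's theorem provides a unitary $W$ carrying $\eta$ to
$\eta \oplus \lambda$ modulo compact operators.  With $V$ as in
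Proposition~\ref{prop:gamma}, put
\[
T = W^* (1 \oplus V) W.
\]
This is an isometry with one-dimensional cokernel that commutes with
$\eta$ modulo compact operators.  If $a$ is self-adjoint and $\eta(a)$
is invertible, then (b) gives
\begin{equation}
\label{eq:transfer}
\ind(\eta,T;a) = \ind(\eta \oplus \lambda, 1 \oplus V; a) =
\ind(\lambda,V;a).
\end{equation}
Let $\psi_k$, $\phi_k$ and $E_k$ be obtained from $\eta$ and $T$ as in
section~\ref{sec:truncation}.

Let $\tau$ be any finite-dimensional representation of $\Lambda$.  The
spectrum of $\eta(a_\tau)$ lies in $\{-\kappa\} \cup [\kappa,\infty)$,
and hence so does that of $\lambda(a_\tau)$.  The negative spectral
subspace of $\lambda(a_\tau)$ is therefore $\Hom_\Lambda(\tau,\lambda)$.
This space is zero.  Otherwise the infinite group $q(\Lambda)$ would
preserve a nonzero finite-dimensional subspace of $\lambda$, and would
act on it by unitary matrices all of whose entries tend to zero at
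infinity.  By (\ref{eq:transfer}),
\[
\ind(\eta,T;a_\tau) = 0.
\]

Take $k$ so large that $\|E_k(s)\| < \kappa$ for all $s \in S$ and
$d(\phi_k,\psi_k) \leq \kappa/2$.  Since $E_k(1) = 0$, the estimate
used for (\ref{eq:uniform}) shows that $\|E_k(a_\tau)\| < \kappa$ for
every $\tau$.  Proposition~\ref{prop:index} now gives
\[
m_\tau(\psi_k) = m_\tau(\eta_{\leq k})
\]
for every $\tau$, with the same $k$.

Let $\sigma$ be a finite-dimensional representation of $\Lambda$.
Summing over the irreducible $\tau$ and using (\ref{eq:plusone}), we
find
\[
\sum_\tau m_\tau(\psi_k \oplus \sigma) \dim \tau
= \dim (\eta_{\leq k} \oplus \sigma)
= \dim (\psi_k \oplus \sigma) - 1.
\]
By Corollary~\ref{cor:cells}, $\psi_k \oplus \sigma$ is at distance at
least $\kappa$ from every representation of $\Lambda$.  Therefore
$\phi_k \oplus \sigma$ is at distance at least $\kappa/2$.
\end{proof}

We now compare this obstruction with the cohomological ones.  A
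self-adjoint matrix $a$ over $\mb C[G]$ which is invertible over $C^*G$
determines a class $[a] \in K_0(C^*G)$, that of its negative spectral
projection.  These classes generate $K_0(C^*G)$.  The value of our
asymptotic representation on $[a]$ is the integer $\nu(\psi_k(a))$,
defined for large $k$.  The obstructions of \cite{dadarlat} are values
on classes in the image of the assembly map
\[
\mu\co K_0^G(\underline{E}G) \to K_0(C^*G).
\]

\begin{cor}
\label{cor:invisible}
Suppose that $q$ is the identity in Theorem~\ref{thm:main}.  For each
$x$ in the image of $\mu$ and all large $k$, the value of $\phi_k$ on
$x$ equals that of the representation $\eta_{\leq k} \oplus 1$.
\end{cor}

\begin{proof}
Regard $\gamma$ as a $K$-homology class of $C^*G$.  Since $V^*$
represents $\gamma$, Proposition~\ref{prop:index} and
(\ref{eq:transfer}) show that
\[
\nu(\psi_k(a)) = \nu(\eta_{\leq k}(a)) + \langle [a], \gamma \rangle
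\]
for large $k$.  It remains to see that $\langle x, \gamma \rangle =
\langle x, 1 \rangle$, where $1$ is the trivial representation.  Write
$x = \mu(z)$ with $z \in KK^G(C_0(X),\mb C)$ and $X$ proper and
cocompact.  As descent preserves Kasparov products,
\[
\langle \mu(z), \gamma \rangle = \langle \mu(z \otimes \gamma), 1
\rangle.
\]
The second property of $\gamma$ gives $z \otimes \gamma = z$.
\end{proof}

Thus the cohomological obstructions are incomplete for all of these
groups, including those already known to be unstable.  This contrasts
with the low-dimensional groups studied by Willett \cite{willett}, for
which they are the only obstructions after adding a representation.

\section{Examples}

A finitely generated linear group, over any field, is residually
finite by Malcev's theorem.  It embeds coarsely in Hilbert space by
\cite{ghw}, and so has a $\gamma$-element.  Any such group can
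therefore serve as $Q$ in Theorem~\ref{thm:main}.  We refer to
\cite{bhv} for the standard facts about property (T) used below,
including that it implies finite generation.

\subsection{Lattices}

Let $G$ be an infinite linear group with property (T).  Taking
$\Lambda = G = Q$ shows that $G$ is not weakly stable.  This applies to
$\SL_n(\mb Z)$ for $n \geq 3$, and to ${\rm Sp}_{2g}(\mb Z)$ for $g \geq
2$.

More generally, let $G$ be a lattice, cocompact or not, in a connected
simple Lie group of real rank at least two.  Then $G$ has property
(T), and its image under the adjoint representation is infinite.
Hence $G$ is not weakly stable.  The same holds for lattices in ${\rm
  Sp}(n,1)$ with $n \geq 2$, and in $F_{4(-20)}$.

\subsection{Groups with linear quotients}

Taking $\Lambda = G$ and letting $q$ vary gives the following
restriction.  If a Kazhdan group is weakly stable, then every
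homomorphism from it to $\GL_n(K)$ has finite image, for every $n$ and
every field $K$.

For example, the automorphism group of a free group of rank $n \geq 6$
has property (T) \cite{kkn} and maps onto $\GL_n(\mb Z)$, so it is not
weakly stable.  Neither is any finite central extension of one of the
lattices above, whether or not the extension is residually finite.

\subsection{Groups with Kazhdan subgroups}

Taking $Q = G$ shows that a finitely generated linear group containing
an infinite Kazhdan subgroup $\Lambda$ is not weakly stable.  Here the
spaces of irreducible representations of $G$ may have arbitrarily
large dimension.  They play no role, because dimension factors through
the restriction map $\pi_0 R[G] \to \pi_0 R[\Lambda]$.

\section{Representation ring spectra of extensions}

Ramras \cite{ramrasperiodicity} observed that in the examples then
known, deformation $K$-theory is $2$-periodic above the rational
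cohomological dimension of the group minus two.  A normal Kazhdan
subgroup destroys this pattern.

\begin{prop}
Let $G$ be finitely generated, and $\Lambda$ a finitely generated
normal subgroup with property (T;FD).  Then $R[G/\Lambda]$ is a retract
of $R[G]$.
\end{prop}

\begin{proof}
The vectors fixed by $\Lambda$ in a finite-dimensional representation
$\rho$ of $G$ form a representation of $G/\Lambda$.  They are the
negative spectral subspace of the invertible matrix $\rho(\Delta -
\kappa)$, and so vary continuously with $\rho$.  This defines a
continuous homomorphism $\Rep(G) \to \Rep(G/\Lambda)$, left inverse to
pullback.
\end{proof}

\begin{cor}
For each $m \geq 3$ there is a torsion-free hyperbolic group $G$, of
cohomological dimension at most two, such that $\beta\co \pi_j {\cal
  K}G \to \pi_{j+2} {\cal K}G$ fails to be an isomorphism for $j = m-3$
or for $j = m-2$.
\end{cor}

\begin{proof}
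Ollivier and Wise \cite{ollivierwise} showed that every finitely
presented group is the quotient of such a group $G$ by a normal
Kazhdan subgroup.  Apply this to $\mb Z^m$.  By
\cite[Section~4.1]{lawson} we have $\pi_m R[\mb Z^m] \cong \mb Z$, so
$\pi_m R[G] \neq 0$.  The result follows from the exact sequence
\[
\pi_{m-2} {\cal K}G \stackrel{\beta}{\to} \pi_m {\cal K}G \to \pi_m
R[G] \to \pi_{m-3} {\cal K}G \stackrel{\beta}{\to} \pi_{m-1} {\cal
  K}G.
\]
\end{proof}

We end with two cases of the stability problem that this paper does
not decide.  The first is that of an infinite residually finite
Kazhdan group with no suitable quotient $Q$.  The proof of
Theorem~\ref{thm:main} would go through given any Fredholm operator of
nonzero index commuting with $\lambda$ modulo compact operators, but we
do not know that one always exists.  The second is the remaining
exception in \cite{blsw}, the cocompact lattices in ${\rm S}{\rm
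  O}(2m+1,1)$.  Do their higher-dimensional cells give an obstruction
that takes the place of (\ref{eq:dimension})?

\begin{thebibliography}{99}

\bibitem{blsw} U.~Bader, A.~Lubotzky, R.~Sauer and S.~Weinberger,
  Stability and instability of lattices in semisimple groups, {\em
    J. Anal. Math.} 151 (2023).

\bibitem{beckerlubotzky} O.~Becker and A.~Lubotzky, Group stability and
  property (T), {\em J. Funct. Anal.} 278 (2020).

\bibitem{bhv} B.~Bekka, P.~de la Harpe and A.~Valette, {\em Kazhdan's
    Property (T)}, Cambridge University Press, 2008.

\bibitem{dadarlat} M.~Dadarlat, Obstructions to matricial stability of
  discrete groups and almost flat $K$-theory, {\em Adv. Math.} 384
  (2021).

\bibitem{ess} S.~Eilers, T.~Shulman and A.~S{\o}rensen, $C^*$-stability
  of discrete groups, {\em Adv. Math.} 373 (2020).

\bibitem{ghw} E.~Guentner, N.~Higson and S.~Weinberger, The Novikov
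  conjecture for linear groups, {\em Publ. Math. IH\'ES} 101 (2005).

\bibitem{kkn} M.~Kaluba, D.~Kielak and P.~Nowak, On property (T) for
  ${\rm Aut}(F_n)$ and $\SL_n(\mb Z)$, {\em Ann. of Math.} 193 (2021).

\bibitem{kasparov} G.~Kasparov, Equivariant $KK$-theory and the Novikov
  conjecture, {\em Invent. Math.} 91 (1988).

\bibitem{kazhdan} D.~Kazhdan, On $\varepsilon$-representations, {\em
    Israel J. Math.} 43 (1982).

\bibitem{kubota} Y.~Kubota, The relative Mishchenko--Fomenko higher
  index and almost flat bundles II: almost flat index pairing, {\em
    J. Noncommut. Geom.} 16 (2022).

\bibitem{lawson} T.~Lawson, The Bott cofiber sequence in deformation
  $K$-theory and simultaneous similarity in $\Uni(n)$, {\em
    Math. Proc. Cambridge Philos. Soc.} 146 (2009).

\bibitem{leeszczarba} R.~Lee and R.~Szczarba, On the torsion in
  $K_4(\mb Z)$ and $K_5(\mb Z)$, {\em Duke Math. J.} 45 (1978).

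\bibitem{lubotzkyzimmer} A.~Lubotzky and R.~Zimmer, Variants of
  Kazhdan's property for subgroups of semisimple groups, {\em Israel
    J. Math.} 66 (1989).

\bibitem{ollivierwise} Y.~Ollivier and D.~Wise, Kazhdan groups with
  infinite outer automorphism group, {\em Trans. Amer. Math. Soc.} 359
  (2007).

\bibitem{ramrasperiodicity} D.~Ramras, Periodicity in the stable
  representation theory of crystallographic groups, {\em Forum Math.}
  26 (2014).

\bibitem{ramrasas} D.~Ramras, The topological Atiyah--Segal map,
  arXiv:1607.06430.

\bibitem{soule} C.~Soul\'e, The cohomology of $\SL_3(\mb Z)$, {\em
    Topology} 17 (1978).

\bibitem{tu} J.-L.~Tu, The gamma element for groups which admit a
  uniform embedding into Hilbert space, {\em Oper. Theory Adv. Appl.}
  153 (2005).

\bibitem{voi76} D.~Voiculescu, A non-commutative Weyl--von Neumann
  theorem, {\em Rev. Roumaine Math. Pures Appl.} 21 (1976).

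\bibitem{voi83} D.~Voiculescu, Asymptotically commuting finite rank
  unitary operators without commuting approximants, {\em Acta
    Sci. Math. (Szeged)} 45 (1983).

\bibitem{wang} P.~S.~Wang, On isolated points in the dual spaces of
  locally compact groups, {\em Math. Ann.} 218 (1975).

\bibitem{wassermann} S.~Wassermann, $C^*$-algebras associated with
  groups with Kazhdan's property T, {\em Ann. of Math.} 134 (1991).

\bibitem{willett} R.~Willett, Conditional representation stability,
  classification of $*$-homomorphisms, and relative eta invariants,
  arXiv:2408.13350.

\end{thebibliography}

\end{document}
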